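\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[matrix,arrow]{xy}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sph}{\mathrm{S}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\tH}{\widetilde{\mathbf{H}}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\DM}{\mathrm{DM}^{\mathrm{eff}}(k,\Q)}
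\newcommand{\HI}{\mathrm{HI}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KW}{\mathrm{KW}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Lmot}{L_{\mathrm{mot}}}
\newcommand{\piA}{\pi^{\A^1}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Serre finiteness in unstable motivic homotopy theory]{Serre finiteness and rational homotopy types in unstable motivic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
All the $\A^1$-homotopy sheaves of simply connected motivic spheres over an arbitrary field are computed modulo sheaves of finite exponent. The answer consists of motivic cohomology sheaves and at most four copies of the Witt sheaf. It rests on a description of rational $1$-effective $\Sph^1$-spectra in terms of Voevodsky motives and real points. The same description gives a Quillen model for every $\A^1$-simply connected smooth variety over a perfect field.
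\end{abstract}

\maketitle

\section{Introduction}

Serre's finiteness theorem says that the group $\pi_i(\Sph^n)$ is finite unless $i=n$, or $n$ is even and $i=2n-1$. In the homotopy theory of smooth varieties over a field $k$ \cite{MV99} the spheres form a two-parameter family $\Sph^{p,q}=\Sph^{p-q}\wedge\Gm^{\wedge q}$, and homotopy groups are replaced by Nisnevich sheaves $\piA_i$. For a simply connected sphere with $q\ge1$ the first nontrivial sheaf is Milnor--Witt $\mathrm K$-theory \cite{Mo12}. Few of the higher ones are known.

The stable rational counterpart of Serre's theorem is well understood. The plus part of the rational sphere spectrum is rational motivic cohomology \cite{CD19}. With the minus part in view, Ananyevskiy \cite{An17} computed the rational operations and cooperations in derived Witt theory, and Ananyevskiy, Levine and Panin \cite{ALP17} then identified that part with the rational Witt sheaf. The $\eta$-inverted sphere was later computed integrally by Bachmann and Hopkins \cite{BH20}.

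The unstable problem was taken up by Asok, Fasel and Hopkins \cite{AFH22}. They found the rational homotopy types of $\Sph^{2q-1,q}$ and $\Sph^{2q,q}$ when $k$ is not formally real. In this paper we treat all simply connected spheres over all fields, we bound the torsion, and we extend the rational description from spheres to varieties.

Let $\HH^j(q)$ be the sheaf associated to $U\mapsto H^j(U,\Z(q))$ and let $\W$ be the unramified Witt sheaf. Write $A\sim B$ if two sheaves become isomorphic modulo the Serre class of sheaves of finite exponent. This class takes the place of finite groups: already $\mathbf K^M_j/2$ has infinite groups of sections. Our results are as follows (see Theorems~\ref{thm:spheres}, \ref{thm:square}, \ref{thm:real} and~\ref{thm:lie}).

\begin{theorem}\label{thm:intro_spheres}
Let $k$ be a field, $q\ge 1$ and $n=p-q\ge2$. Then for every $i\ge 2$
\[
\piA_i(\Sph^{p,q})\sim \tH^{p-i}(q)\oplus\big[\tH^{2p-1-i}(2q)\big]_{2\mid p}\oplus\big[\W\big]_{i=n}\oplus\big[\W\big]_{2\mid n,\ i=2n-1},
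\]
where a bracketed summand is present only under the indicated condition. Here $\tH^j(q)=\HH^j(q)$ unless $j=1$ and $q$ is even. In that case there is an exact sequence
\[
0\to\W\to\tH^1(q)\to\HH^1(q)\to0
\]
modulo sheaves of finite exponent. The same formula holds for $\PP^1\simeq\Sph^{2,1}$ and $\A^2-\{0\}\simeq\Sph^{3,2}$. The exponents involved are bounded in terms of $p,q,i$ and the characteristic of $k$.
\end{theorem}

\begin{theorem}\label{thm:intro_square}
Let $k$ be a perfect field, let $E$ be a rational $1$-effective motivic $\Sph^1$-spectrum, and let $LE$ be its Voevodsky motive regarded as an $\Sph^1$-spectrum. Then the square
\[
\xymatrix{E\ar[r]\ar[d]&LE\ar[d]\\ \W_\Q\wedge E\ar[r]&\W_\Q\wedge LE}
\]
is cartesian. The lower row vanishes if $k$ is not formally real. For $k=\R$ it is obtained by tensoring $\W_\Q$ with the map $E(\R)\to E(\CC)^{hC_2}$.
\end{theorem}

\begin{theorem}\label{thm:intro_lie}
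Let $X$ be a pointed $\A^1$-simply connected smooth variety over a perfect field $k$. There is a natural Lie algebra $\fm_X$ in $\DM$, whose Chevalley--Eilenberg complex is the motive of $X$, and a long exact sequence of sheaves
\[
\dots\to\mathbf V_i\to\piA_i(X)\otimes\Q\to H_{i-1}(\fm_X)\to\mathbf V_{i-1}\to\dots
\]
in which the $\mathbf V_i$ are $\W_\Q$-modules. They vanish if $k$ is not formally real. For $k=\R$ one has $\mathbf V_i=\pi_i(\Phi)\otimes\W_\Q$, where $\Phi$ is the homotopy fiber of $X(\R)_\Q\to (X(\CC)_\Q)^{hC_2}$.
\end{theorem}

The last theorem explains the shape of the first one. The complex points of $\Sph^{p,q}$ form a $p$-sphere, and its one or two rational homotopy groups correspond to motivic cohomology of weights $q$ and $2q$. The real points form an $n$-sphere, which accounts for the Witt sheaves in degrees $n$ and $2n-1$. The Witt sheaves inside $\tH^1$ lie in degrees $p-1$ and $2p-2$. They come from the classes on the complex sphere that are fixed by conjugation, and they do not survive $\PP^1$-stabilization. Particular non-torsion classes over formally real fields appear in \cite{AF14} and \cite{AWW17}.

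Theorem~\ref{thm:intro_spheres} does not depend on the Beilinson--Soul\'e conjecture. That conjecture would add that $\HH^j(q)=0$ for $j\le0$, so that almost all the sheaves $\piA_i(\Sph^{p,q})$ have finite exponent. We give no explicit values for the exponents, and we do not treat the spheres $\Sph^{q+1,q}$ with $q\ge3$, which are not simply connected.

Among related results, the Freudenthal theorem of Asok, Bachmann and Hopkins \cite{ABH23} compares unstable and stable homotopy sheaves in a range of degrees, and \cite{ABEH25} identifies the real \'etale localization of motivic spaces. Coalgebras of chains on motivic spaces were studied by Guzman \cite{Gu19}, and rational homotopy types inside Voevodsky motives by Iwanari \cite{Iw20}. The work closest to Theorem~\ref{thm:intro_square} is that of Bachmann, Yakerson and Feld on the conservativity of $\Gm$-stabilization \cite{BY20,Bac20,Fe20}. It proceeds through a comparison of hearts, which turns out to fail in weight one over $\R$ (Remark~\ref{rem:BY}). We therefore prove the conservativity that we need directly.

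The proof has two parts. For Theorem~\ref{thm:intro_square} the main step is to show that the sections of a strictly $\A^1$-invariant sheaf with residues in a suitable subsheaf form a strictly $\A^1$-invariant sheaf again (Theorem~\ref{thm:key}). To pass from torsion to finite exponent we use a finiteness property of $\Z(q)$ and $\W$. It is inherited from the geometric models of algebraic and hermitian $\mathrm K$-theory, and it plays the part of finite generation in Serre's argument. The idea of approaching Serre's theorem through these two theories comes from \cite{CD19,An17,ALP17,AFH22}. The Goodwillie tower then carries the result from spectra to spaces.

Section~2 lists the known results that we use. Section~3 deals with residues and transfers, and Sections~4 and~5 contain the proof of Theorem~\ref{thm:intro_square}. The finiteness property is established in Section~6. The last two sections are devoted to spheres and to Lie models.

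\section{Recollection on motivic $\Sph^1$-spectra}

The base field $k$ is perfect unless stated otherwise, and sheaves are Nisnevich sheaves on smooth $k$-varieties. Presheaves are extended by colimits to localizations of smooth varieties and to fields. We work with $\infty$-categories and write $[-,-]$ for homotopy classes of maps.

\begin{definition}
Let $\cS$ be the category of $\A^1$-invariant sheaves of spectra and let $\sigma^\infty\colon\cS\rightleftarrows\SH(k)\colon\omega^\infty$ be the $\Gm$-stabilization adjunction. The suspension spectrum of a pointed presheaf $X$ in $\cS$ is denoted $\Sigma^\infty X$. Put
\[
G=\Sigma^\infty(\Gm,1),\qquad G^q=G^{\wedge q},\qquad \Omega_G=\iHom(G,-).
\]
Let $\cD\subset\cS$ be the category of rational objects. The category $\cD(1)$ of \textit{$1$-effective} objects is the localizing subcategory generated by $G_\Q\wedge U_+$ with $U$ smooth. It is a tensor ideal, and it is the left orthogonal of the class of objects $B\in\cD$ with $\Omega_GB=0$.
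\end{definition}

\begin{theorem}[Morel {\cite{Mo05,Mo12}}]\label{thm:morel}\
\begin{enumerate}
\item Homotopy sheaves define a $t$-structure on $\cS$ with convergent Postnikov towers. Its heart is the category $\HI$ of strictly $\A^1$-invariant sheaves, an exact subcategory of all abelian sheaves. Motivic localization $\Lmot$ and smash products preserve connective objects. One has $\pi_i\Omega_GE=(\pi_iE)_{-1}$, where $M_{-1}(U)$ is the kernel of $M(U\times\Gm)\to M(U\times 1)$.
\item An abelian sheaf with $\A^1$-invariant $H^0$ and $H^1$ belongs to $\HI$. For $M\in\HI$ and $X$ smooth and connected, $M(X)$ injects into $M(k(X))$ and is the intersection of the groups $M(\cO_{X,x})$ over the points of codimension one.
\item For $a\ge0$ and $b\ge1$ one has $\pi_0G^b=\mathbf K^{MW}_b$ and $[G^a,G^b]=K^{MW}_{b-a}(k)$, and $\sigma^\infty$ is bijective on the latter group. The inversion of $\Gm$ and the switch of $G\wedge G$ both have class $-\langle-1\rangle$.
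\item On pointed presheaves of spaces $\Lmot$ preserves connectivity and fiber sequences with simply connected base. A simply connected sheaf of spaces is $\A^1$-invariant if and only if its homotopy sheaves lie in $\HI$.
\end{enumerate}
\end{theorem}

For the fiber sequences see also \cite[\S2.3]{AWW17}. It follows from (4) that $\Lmot$ commutes with $\Omega^\infty$ on $1$-connective presheaves of spectra.

\begin{definition}
Write $G_\Q=G^+\oplus G^-$, where the inversion acts by $-1$ on $G^+$ and by $1$ on $G^-$. This matches the usual splitting $\SH(k)_\Q=\SH(k)_\Q^+\times\SH(k)^-_\Q$. Put $\Omega^\pm=\iHom(G^\pm,-)$. These endofunctors of $\cD$ are $t$-exact and preserve colimits. Let $\rho\colon\Sph^0\to G$ be given by the point $-1$. It is fixed by the inversion, so rationally it lands in $G^-$.
\end{definition}

\begin{lemma}\label{lm:minus}\
\begin{enumerate}
\item One has $G^+\wedge G^-=0$. The switch of $G^\pm\wedge G^\pm$ equals $\mp1$. The Hopf map $\eta\colon G\wedge G\to G$ vanishes on $G^+\wedge G^+$.
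\item The map $\rho$ makes $G^-$ an idempotent algebra in $\cD$, and $G^-\simeq\W_\Q$. It vanishes if $k$ is not formally real.
\item For $k=\Q$ or $\R$, real realization is an equivalence between $\W_\Q$-modules in $\cD$ and $D(\Q)$, with inverse $V\mapsto V\otimes\W_\Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:morel}(3), claim (1) and the invertibility of $\rho\wedge\id\colon G^-\to G^-\wedge G^-$ can be checked in $\SH(k)_\Q$. There $\eta$ is zero on the plus part and $\eta\rho=-2$ on the minus part, and the claims follow.

The object $G$ acts invertibly on $G^-$-modules. Hence $\sigma^\infty$ and $\omega^\infty$ identify these modules with $\SH(k)_\Q^-$. If $k$ is not formally real, then $[G^-,G^-]=W(k)_\Q=0$ and $\W_\Q=0$. Otherwise $k$ has characteristic zero and $G^-\simeq\W_\Q$ by the main theorem of \cite{ALP17}. Claim (3) is the rational form of Bachmann's equivalence between $\SH(k)[\rho^{-1}]$ and sheaves of spectra on the space of orderings of $k$ \cite{Bac18}.
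\end{proof}

\begin{definition}
Let $\gamma^*\colon\cD\rightleftarrows\DM\colon\gamma_*$ be the functors of adding and forgetting transfers. Both preserve colimits, and $\gamma^*$ is symmetric monoidal. Put $L=\gamma_*\gamma^*$. The inversion acts by $-1$ on $\Q(1)[1]=\cO^\times\otimes\Q$, so $\gamma^*G^-=0$ and $\gamma^*G^+=\Q(1)[1]$.
\end{definition}

\begin{theorem}\label{thm:motives}\
\begin{enumerate}
\item The functor $L$ preserves connective objects, and $\Omega_GL(G^+\wedge A)\simeq LA$ for $A\in\cD$.
\item The functor $\gamma_*$ is fully faithful.
\item The functor $L$ preserves $\cD(1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Claim (1) consists of Voevodsky's strict homotopy invariance and cancellation theorems \cite{MVW06,Vo10}. Claim (2) holds because $\DM$ is the \'etale localization of $\cD$ in characteristic zero \cite[Appendix~B]{Ay14}, and its further localization at relative Frobenius maps in positive characteristic \cite{Ve17}. By cancellation and the equivalence $\mathrm{DM}(k,\Q)\simeq\SH(k)^+_\Q$ \cite[\S16]{CD19}, the object $LE$ is a summand of $\omega^\infty\sigma^\infty E$. The functor $\omega^\infty$ preserves $1$-effective objects \cite{Le08,BE21}, which gives (3).
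\end{proof}

\section{Residues and transfers}

In this section fields are finitely generated over $k$, apart from algebraic closures. A \textit{valuation ring} is the local ring $\cO$ of a smooth variety at a point of codimension one. We write $F$, $\kappa$, $v$ and $u$ for its fraction field, residue field, valuation and a uniformizer. Since $k$ is perfect, every finite extension of $F$ is the fraction field of a valuation ring dominating $\cO$.

\begin{definition}
A sheaf of $\Q$-vector spaces $M\in\HI$ is \textit{oriented} if $\Omega^-M=0$. Then $M_{-1}$ and its subobjects in $\HI$ are oriented too. For a unit $a$ on $X$ and $c\in M_{-1}(X)\subset M(X\times\Gm)$, the \textit{symbol} $[a]c\in M(X)$ is the pullback of $c$ along $(\id,a)$.
\end{definition}

Let $V$ be a localization of a smooth variety and let $u$ be a function cutting out a regular divisor $D$. Homotopy purity \cite{MV99} gives an exact sequence
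\begin{equation}\label{eq:purity}
0\to M(V)\to M(V-D)\xrightarrow{\partial}M_{-1}(D).
\end{equation}
It is natural for maps $V'\to V$ such that the pullback of $u$ again cuts out a regular divisor. For a field $K$, strict $\A^1$-invariance gives the exact sequence
\begin{equation}\label{eq:milnor}
0\to M(K)\to M(K(t))\xrightarrow{(\partial_x)}\bigoplus_{x}M_{-1}(K(x))\to0,
\end{equation}
where $x$ runs over the closed points of $\A^1_K$.

\begin{lemma}\label{lm:residues}
Let $M$ be oriented and let $\cO$ be a valuation ring.
\begin{enumerate}
\item One has $[ab]c=[a]c+[b]c$ for sections $c$ of $M_{-1}$, and $[a][b]c=-[b][a]c$ for sections $c$ of $M_{-2}$.
\item One has $\partial([a]c)=v(a)\,c|_\kappa$ for $a\in F^\times$ and $c\in M_{-1}(\cO)$. After passing to a Nisnevich neighborhood of the closed point, any $m\in M(F)$ has the form $m_0+[u]c$ with $m_0\in M(\cO)$ and $c\in M_{-1}(\cO)$.
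\item The residue $\partial=\partial_\cO$ does not depend on $u$. If $\cO'$ dominates $\cO$ with ramification index $e$, then $\partial_{\cO'}m=e\,(\partial_\cO m)|_{\kappa'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The difference $[ab]c-[a]c-[b]c$ is the value at $(a,b)$ of $\eta^*c\in M_{-2}=\Omega^+\Omega^+M$. So (1) follows from Lemma~\ref{lm:minus}(1).

Naturality of \eqref{eq:purity} for the graph $\Spec\cO\to\A^1_\cO$ of $u$ gives $\partial([u]c)=c|_\kappa$. The general formula follows by (1). In a Nisnevich neighborhood $\partial m$ lifts to a section $c$, and then $m-[u]c$ has no residue. This proves (2). Applying the formula over $\cO'$ to $m_0+[u]c$ we obtain (3).
\end{proof}

The next lemma uses the Bass--Tate transfers, as in \cite[Chapter~4]{Mo12}.

\begin{lemma}\label{lm:transfers}
Let $M$ be oriented and put $P=M_{-1}$.
\begin{enumerate}
\item For every field $K$ one has $P(K)\cong P(\overline K)^{\operatorname{Aut}(\overline K/K)}$.
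\item The sheaf $P$ admits the structure of a presheaf with transfers.
\item Let $N$ be the image of a morphism of sheaves $\phi\colon N_0\to P$, where $N_0$ is a sheaf of $\Q$-vector spaces with transfers. Then $N$ is \emph{saturated}: $N(K)=P(K)\cap N(K')$ for every finite extension $K'/K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $x\in\A^1_K$ be a closed point whose minimal polynomial factors over $\overline K$ as $f=\prod_j(t-x_j)^e$. For $c\in P(K(x))$ let $c_j\in P(\overline K)$ be its image under $x\mapsto x_j$. By \eqref{eq:milnor} there is $m\in M(K(t))$, unique up to a constant, whose only residue on $\A^1_K$ is $c$ at $x$. Put $\tau(c)=-\partial_\infty m\in P(K)$. By Lemma~\ref{lm:residues} and \eqref{eq:milnor},
\begin{equation}\label{eq:split}
m-e\sum_j[t-x_j]c_j\in M(\overline K),\qquad\text{hence}\qquad \tau(c)|_{\overline K}=e\sum_jc_j.
\end{equation}
If $c$ comes from $P(K)$, we may take $m=[f]c$, and then $\tau(c)=(\deg f)\,c$. Thus $P(K)\to P(K(x))$ is injective. If instead the image of $c$ in $P(\overline K)$ is invariant, then by \eqref{eq:split} it is the image of $\tau(c)/\deg f$. Every finite extension is a tower of simple ones, so (1) follows. Together with Theorem~\ref{thm:morel}(2) it shows that $P$ takes all field extensions to injections.

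(2) Let $Z$ be a finite correspondence from a connected $X$ to $Y$ and let $c\in P(Y)$. Call $x\colon\Spec K\to X$ a \textit{test point} if $Z\circ x=\sum n_jy_j$ with $y_j\in Y(K)$. Every field-valued point becomes a test point after a finite extension. It suffices to find $Z^*c\in P(X)$ such that
\begin{equation}\label{eq:test}
x^*Z^*c=\sum n_j\,y_j^*c
\end{equation}
for all test points. Indeed, this property determines $Z^*c$ and implies additivity and compatibility with composition.

By (1) there is a unique $z\in P(k(X))$ satisfying \eqref{eq:test} at the generic point. Let $\cO$ be the local ring of $X$ at a point of codimension one. Choose a finite extension of $k(X)$ which is a test point, and a valuation ring $\cO'$ of this extension dominating $\cO$. The components of $Z$ are finite over $X$, so the $y_j$ extend to $\cO'$, and $Z|_{\cO'}=\sum n_jy_j$ as correspondences. The image of $z$ is therefore $\sum n_jy_j^*c\in P(\cO')$. Lemma~\ref{lm:residues}(3) for $P$ and claim (1) for $P_{-1}$ give $\partial_\cO z=0$. Thus $z\in P(X)$, and \eqref{eq:test} holds in codimension at most one. Put $Z^*c=z$.

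Any other point lies on a connected smooth divisor $D$ in an open subset of $X$. By the above, $(Z^*c)|_D$ and $(Z|_D)^*c$ agree at the generic point of $D$, so they are equal. Now \eqref{eq:test} follows by induction on $\dim X$.

(3) Let $c\in P(K)$ and $c|_{K'}=\phi(b)$. Over $\overline K$ the transfer $\operatorname{Tr}_{K'/K}b$ is a sum of $[K':K]$ conjugates of $b$, and $\phi$ takes each of them to $c$. Hence $\phi(\operatorname{Tr}_{K'/K}b)=[K':K]\,c$.
\end{proof}

\begin{lemma}\label{lm:model}
Let $X$ be a connected smooth variety of dimension $d$, let $\cO$ be a valuation ring and let $f\in X(F)$. There is a smooth $\cO$-scheme $V$ with special fiber $\A^d_\kappa$, whose generic fiber is open in $X_F$, and such that $f$ extends to a section of $V$.
\end{lemma}
\begin{proof}
This is the usual dilatation. Near $f$ we may write $X=\{g=0,\,h\ne0\}$ in $\A^d\times\A^1$, with coordinates $(x,y)$ and with the derivative $g_y$ invertible on $X$. Let $f=(a,b)$. For large $r$ the polynomials
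\[
\tilde g(s,z)=\frac{g(a+u^{2r}s,\,b+u^rz)}{u^r\,g_y(a,b)},\qquad \tilde h(s,z)=\frac{h(a+u^{2r}s,\,b+u^rz)}{h(a,b)}
\]
have coefficients in $\cO$ and are congruent to $z$ and to $1$ modulo $u$. Take $V=\{\tilde g=0,\,\tilde h\neq0\}\subset\A^{d+1}_\cO$ with the section $s=z=0$.
\end{proof}

\begin{theorem}\label{thm:key}
Let $M$ be oriented and let $N\subset M_{-1}$ be a saturated subsheaf of $\Q$-vector spaces lying in $\HI$. Then there is a subsheaf $M'\subset M$ lying in $\HI$ with $M'_{-1}=N$.
\end{theorem}
\begin{proof}
For a field $K$ let $M'(K)$ consist of the $m\in M(K)$ such that $\partial_\cO(m|_F)\in N(\kappa)$ for every valuation ring $\cO$ and every $k$-embedding $K\to F$. For a connected smooth $X$ put $M'(X)=M(X)\cap M'(k(X))$. If $K'/K$ is finite, then
\begin{equation}\label{eq:descent}
M'(K)=\{m\in M(K)\mid m|_{K'}\in M'(K')\}.
\end{equation}
To see this, extend $\cO$ to a compositum of $F$ and $K'$, and use Lemma~\ref{lm:residues}(3) and the saturation of $N$.

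\textit{Step 1: $M'$ is a subsheaf of $M$.} Let $m\in M'(X)$ and let $f\in X(F)$ be a point that need not be dominant. Take $V$ as in Lemma~\ref{lm:model}. The residue of $m$ along the special fiber is an element $c\in M_{-1}(\A^d_\kappa)=M_{-1}(\kappa)$. Restricting to the section we get $c=\partial_\cO f^*m$. The local ring of $V$ at the generic point of the special fiber is a valuation ring whose fraction field contains $k(X)$. Hence $c$ vanishes in $M_{-1}/N$ at the generic point of $\A^d_\kappa$. This quotient lies in $\HI$, so $c\in N(\kappa)$.

Thus $M'$ is stable under all pullbacks. It is a sheaf because Nisnevich covers split at generic points.

\textit{Step 2: $[a]c\in M'(K)$ for $a\in K^\times$ and $c\in N(K)$.} We may assume that $K=F$ and compute $\partial_\cO$. By Lemma~\ref{lm:residues}(2) for $N$ we may write $c=c_0+[u]c_1$ with $c_0\in N(\cO)$ and $c_1\in N_{-1}(\cO)$. Let $a=u^rw$ with $w\in\cO^\times$. Lemma~\ref{lm:residues}(1) gives $[a]c=[a]c_0-[u][w]c_1$. The residue is $(rc_0-[w]c_1)|_\kappa$, which lies in $N(\kappa)$.

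\textit{Step 3: for a closed point $x\in\A^1_K$ and $c\in N(K(x))$ there is $m_x\in M'(K(t))$ whose only residue on $\A^1_K$ is $c$ at $x$.} Choose $m_x\in M(K(t))$ with these residues. The element $m_x-[t]\tau(c)$ has no residue at infinity. Adding a constant to $m_x$, we make its value at infinity zero. Over $\overline K$ the constant in \eqref{eq:split} equals
\[
\big(m_x-[t]\tau(c)\big)-e\sum_j[1-x_j/t]c_j,
\]
which vanishes at infinity. So $m_x=e\sum_j[t-x_j]c_j$ over a finite extension of $K$. Step~2 and \eqref{eq:descent} show that $m_x\in M'(K(t))$.

\textit{Step 4: the quotient sheaf $Q=M/M'$ is $\A^1$-invariant.} By the definition of $M'$, a section of $Q$ vanishing at the generic points is zero. It is therefore enough to show that $Q(\A^1_K)=Q(K)$ for fields $K$. Represent a section of $Q$ over $\A^1_K$ generically by $m\in M(K(t))$. On a Nisnevich neighborhood of a closed point $x$, the element $m$ differs from a section of $M$ by a generically defined section of $M'$. Hence $\partial_xm\in N(K(x))$. Subtracting from $m$ the corresponding elements $m_x$ of Step~3 leaves an element of $M(K)$, as required.

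The long exact cohomology sequence of $0\to M'\to M\to Q\to0$ now shows that $H^0(-,M')$ and $H^1(-,M')$ are $\A^1$-invariant. So $M'\in\HI$ by Theorem~\ref{thm:morel}(2). A section $c\in M_{-1}(K)$, regarded as an element of $M(K(t))$, is the symbol $[t]c$ and has residue $c$ at the origin. Together with Step~2 this gives $M'_{-1}(K)=N(K)$ for all $K$, whence $M'_{-1}=N$.
\end{proof}

\section{Rational $1$-effective spectra}

\begin{lemma}\label{lm:unit}
Let $C\in\cD$ and suppose that $A=\Omega^+C$ is connective. Then $\pi_0A\to\pi_0LA$ is injective. Moreover, if $C'$ is the cofiber of the evaluation $G^+\wedge A\to C$, then $\Omega^+C'$ is $2$-connective.
\end{lemma}
\begin{proof}
For a rational $M\in\HI$ let $\overline M$ be the cokernel of $\rho^*\colon\Omega^-M\to M$. By Lemma~\ref{lm:minus} and the exactness of $\Omega^\pm$, the sheaf $\overline M$ is oriented and $\overline M_{-1}=\Omega^+M$. Taking $M=\pi_0C$ we see from Lemma~\ref{lm:transfers}(2) that $\pi_0A$ is a homotopy invariant sheaf with transfers. It thus lies in the image of $\gamma_*$, and $A\to\pi_0A$ factors through $LA$. This proves the first claim.

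Now take $M=\pi_0(G^+\wedge A)$ and let $N$ be the image of the unit $\pi_0A\to\Omega^+M=\overline M_{-1}$. It is saturated by Lemma~\ref{lm:transfers}(3). Theorem~\ref{thm:key} gives $M'\subset\overline M$ with $M'_{-1}=N$. The map $G^+\wedge A\to\overline M/M'$ has zero adjoint and is surjective on $\pi_0$. Hence $M'=\overline M$ and $N=\Omega^+M$.

The composition $A\to\Omega^+(G^+\wedge A)\to A$ is the identity, and we have just shown that the first map is surjective on $\pi_0$. The complementary summand of $A$ is therefore $1$-connective. Its suspension is $\Omega^+C'$.
\end{proof}

\begin{lemma}\label{lm:module}
If $C\in\cD(1)$ and $\Omega^+C=0$, then $C$ is a $\W_\Q$-module.
\end{lemma}
\begin{proof}
The object $\Omega^-C$ is a module over $G^-=\W_\Q$, and in particular it is $1$-effective. The map $\rho^*\colon\Omega^-C\to C$ becomes an equivalence after applying $\Omega^-$, while $\Omega^+$ kills both sides. Its cofiber is $1$-effective and killed by $\Omega_G$, so it is zero.
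\end{proof}

\begin{theorem}\label{thm:square}
For $E\in\cD(1)$ the fiber of $E\to LE$ is a $\W_\Q$-module. Equivalently, the square of Theorem~\ref{thm:intro_square} is cartesian. If $k$ is not formally real, then $\gamma^*$ is an equivalence from $\cD(1)$ onto the category of motives $N(1)$ with $N\in\DM$.
\end{theorem}
\begin{proof}
The first claim is stable under colimits and shifts, so we may assume that $E=G_\Q\wedge U_+$. Let $C$ be the cofiber of $E\to LE$. By Theorem~\ref{thm:motives} it is bounded below and $1$-effective, and $LC=0$. By Lemma~\ref{lm:module} it suffices to show that $\Omega^+C=0$. Suppose not, and shift $C$ so that $A_0=\Omega^+C$ is connective with $\pi_0A_0\ne0$.

Starting from $C_0=C$, define cofiber sequences
\[
G^+\wedge A_j\to C_j\to C_{j+1},\qquad A_j=\Omega^+C_j.
\]
By Lemma~\ref{lm:unit}, $A_j$ is $2j$-connective. Thus $C_\infty=\varinjlim C_j$ is $1$-effective and killed by $\Omega^+$. It is a $\W_\Q$-module by Lemma~\ref{lm:module}, so $LC_\infty=0$.

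Apply the colimit-preserving functor $\Omega_GL$, which takes $G^+\wedge A_j$ to the $2j$-connective object $LA_j$. Since $\Omega_GLC_\infty=0$, the object $\Omega_GLC_1$ is a colimit of extensions of the $LA_j$ with $j\ge1$, and so it is $2$-connective. Since $LC_0=0$, the same object is $\Sigma LA_0$. Hence $\pi_0LA_0=0$, which contradicts Lemma~\ref{lm:unit}.

If $k$ is not formally real, then $\W_\Q=0$ and $\gamma^*$ is fully faithful on $\cD(1)$. Its image is generated by the motives $M(U)(1)$, and the last claim follows by cancellation.
\end{proof}

\begin{lemma}\label{lm:connected}
If $X$ is a pointed $\A^1$-connected smooth variety, then $\Sigma^\infty X\otimes\Q$ is $1$-effective.
\end{lemma}
\begin{proof}
The generic point of $X$ is homotopic to the base point in $\Lmot X$. So for some dense open $U$ the inclusion $U\to X$ is motivically homotopic to the constant map. The split epimorphism $\Sigma^\infty X_+\to\Sigma^\infty X$ then factors through $\Sigma^\infty(X/U)$. Stratify $X-U$ by smooth varieties with trivial normal bundles. Homotopy purity shows that $\Sigma^\infty(X/U)$ is $1$-effective.
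\end{proof}

\section{Real and complex points}

In this section $k=\Q$ or $\R$. We write $E(\R)$ and $E(\CC)$ for the real and complex realizations of a space or a spectrum. The inclusion of real points gives a natural map $E(\R)\to E(\CC)^{hC_2}$, where $C_2$ acts by conjugation.

\begin{theorem}\label{thm:real}
For $E\in\cD(1)$ the map $\W_\Q\wedge E\to\W_\Q\wedge LE$ is the tensor product of $\W_\Q$ with $E(\R)\to E(\CC)^{hC_2}$.
\end{theorem}
\begin{proof}
Put $k'=k(\sqrt{-1})$. For a presheaf of spaces $Y$ on smooth affine varieties put $Y'(U)=Y(U_{k'})$. The functor $Y\mapsto Y'$ preserves colimits and takes a variety $Y$ to the Weil restriction of $Y_{k'}$. Hence there is a natural $C_2$-equivariant equivalence $Y'(\R)\simeq Y(\CC)$, under which $Y\to Y'$ induces the inclusion of real points. The realization of a spectrum with spaces $B_m$ is the colimit of the realizations of $\Sigma^{-m}\Sigma^\infty B_m$. So the same equivalence holds for spectra.

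Rational motives satisfy Galois descent, that is, $LE\simeq((LE)')^{hC_2}$. Rational homotopy fixed points are a direct summand and commute with realization. Therefore $(LE)(\R)\simeq(LE)(\CC)^{hC_2}$. The inversion of $\CC^\times$ has degree $-1$, so $G^-(\CC)=0$, and Theorem~\ref{thm:square} gives $E(\CC)\simeq(LE)(\CC)$. Since $G^-(\R)=\Q$, the claim follows from Lemma~\ref{lm:minus}(3).
\end{proof}

\begin{corollary}\label{cor:exotic}
For $q\ge1$ the fiber of $(G^+)^{\wedge q}\to\Q(q)[q]$ is $\Sigma^{q-1}\W_\Q$ if $q$ is even, and is zero if $q$ is odd.
\end{corollary}
\begin{proof}
The real realization of $(G^+)^{\wedge q}$ is zero. The complex one is $\Q[q]$, with conjugation acting by $(-1)^q$.
\end{proof}

\begin{corollary}
Let $X$ be an $\A^1$-connected smooth variety. Over a perfect field that is not formally real, its rational $\A^1$-homology sheaves $\HH^{\A^1}_i(X,\Q)$ agree with its Suslin homology sheaves $\HH^S_i(X,\Q)$. Over $\R$ there is a long exact sequence
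\[
\dots\to\HH_i^{\A^1}(X,\Q)\to\HH_i^S(X,\Q)\to H_i\big(X(\CC)/C_2,X(\R);\Q\big)\otimes\W_\Q\to\dots
\]
\end{corollary}
\begin{proof}
Combine Lemma~\ref{lm:connected} with Theorems~\ref{thm:square} and~\ref{thm:real}.
\end{proof}

\begin{remark}\label{rem:BY}
Take $k=\R$ and $M=G_\Q\wedge\Spec\CC_+$. By the two theorems, $M$ is a $1$-effective object of $\HI$ with $\W_\Q\wedge M=0$, and there is an exact sequence
\[
0\to\W_\Q\to M\to\operatorname{Res}_{\CC/\R}\Gm\otimes\Q\to0.
\]
Concretely, $M$ is the rationalization of the sheaf of pairs consisting of a unit on $U_\CC$ and a continuous choice of its argument on $U(\R)$.

This sheaf is not of the form $\omega^\infty B$. Indeed, we could take $B=B^+\oplus B^-$ rational. Then $\omega^\infty B^-$ is a $\W_\Q$-module and a summand of $M$, so it vanishes, while $[\W_\Q,\omega^\infty B^+]=0$. Thus the comparison of hearts conjectured in \cite{BY20} fails in weight one over $\R$, even rationally. Statements of it in weight one, such as the rational one in \cite{Fe20}, have to exclude this field. Our proofs use no result of \cite{BY20,Bac20,Fe20}.
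\end{remark}

\section{Finiteness for $\Z(q)$ and $\W$}

We now return to integral coefficients. A morphism of sheaves is an \textit{isogeny} if its kernel and cokernel have finite exponent. A morphism of spectra or of spaces is an isogeny if it induces one on every homotopy sheaf.

\begin{definition}
An object $E\in\cS$ is \textit{tame} if it is bounded below and the group $[E,\Sigma^jM]$ is torsion for every $j$ and every torsion sheaf $M\in\HI$. By the Postnikov tower, $[E,B]$ is then torsion whenever $B$ is bounded above and has torsion homotopy sheaves.
\end{definition}

\begin{lemma}\label{lm:isogeny}
Let $E$ and $E'$ be tame. If $E_\Q\simeq E'_\Q$, then $\pi_iE\sim\pi_iE'$ for all $i$. Every rational equivalence $E\to E'$ is an isogeny.
\end{lemma}
\begin{proof}
For $B$ bounded above, tameness applied to the cofiber of $B\to B_\Q$ gives
\begin{equation}\label{eq:lift}
[E,B]\otimes\Q\cong[E,B_\Q].
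\end{equation}
Hence multiples of a rational equivalence and of its inverse are induced by maps $\phi\colon\tau_{\le i}E\to\tau_{\le i}E'$ and $\psi\colon\tau_{\le i}E'\to\tau_{\le i}E$. By \eqref{eq:lift} again, $\psi\phi$ and $\phi\psi$ differ from a nonzero integer by torsion elements. After we replace $\psi$ by a multiple, both compositions are a nonzero integer. For the last claim take $\phi$ to be the truncation of the given map.
\end{proof}

\begin{lemma}\label{lm:tame}\
\begin{enumerate}
\item Suspension spectra of smooth varieties are tame. So are the sheaves of finite exponent in $\HI$.
\item Tame objects are closed under shifts, cofibers, retracts and smash products.
\item An object is tame if it receives maps from tame objects with arbitrarily connective cofibers. In particular, connective tame objects are closed under geometric realizations and homotopy orbits of finite groups.
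\item If $E$ is $1$-connective and $\Sigma^\infty\Omega^\infty E$ is tame, then $E$ is tame.
\end{enumerate}
\end{lemma}
\begin{proof}
Cohomology of a variety commutes with filtered colimits of sheaves, which gives (1). In (2) only smash products need an argument. Let $\mathcal T$ be the class of bounded above objects with torsion homotopy sheaves. By (1) it is stable under $\iHom(U_+,-)$. Hence it is stable under $\iHom(E,-)$ for tame $E$, and the claim follows by adjunction.

For (3) note that $[E,\Sigma^jM]$ depends only on $\tau_{\le j}E$, and use skeleta. For (4), the space $\Omega^\infty\Sigma^mE$ is an iterated bar construction on $\Omega^\infty E$, so its suspension spectrum is tame by (2) and (3). The cofiber of $\Sigma^{-m}\Sigma^\infty\Omega^\infty\Sigma^mE\to E$ is $m$-connective, by the Freudenthal theorem on stalks and Theorem~\ref{thm:morel}(1).
\end{proof}

\begin{theorem}\label{thm:tame}
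Let $k$ be a prime field. Then $\W$ and the motivic complexes $\Z(q)$, $q\ge1$, are tame.
\end{theorem}
\begin{proof}
The spectra $\Sigma^\infty\mathrm{BGL}_r$ and $\Sigma^\infty\mathrm{BSp}_{2r}$ are tame by the bar construction. The cofibers of $\mathrm{BGL}_{r-1}\to\mathrm{BGL}_r$ and $\mathrm{BSp}_{2r-2}\to\mathrm{BSp}_{2r}$ are the Thom spaces of the tautological bundles, so they are $r$-connective. Hence $\Sigma^\infty\mathrm{BGL}$ and $\Sigma^\infty\mathrm{BSp}$ are tame. The space $\Z\times\mathrm{BGL}$ represents $\mathrm K$-theory \cite{MV99}, and for $k=\Q$ the space $\Z\times\mathrm{BSp}$ represents symplectic $\mathrm K$-theory \cite{ST15}. By Lemma~\ref{lm:tame}(4) the spectrum $\tau_{\ge1}\omega^\infty\KGL$ is tame, and so is $\tau_{\ge1}\omega^\infty\Sigma^{4,2}\KO$ for $k=\Q$.

\textit{Motivic complexes.} The slice tower filters $\tau_{\ge1}\omega^\infty\KGL$ by the $q$-connective objects $\omega^\infty f_q\KGL$, $q\ge1$, with graded pieces $\Z(q)[2q]$ \cite{Le08}. Every torsion sheaf is the sum of its $2$-primary and odd parts. So it suffices to consider torsion sheaves $M$ on which some $a\in\{2,3\}$ is invertible.

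By the motivic Snaith theorem \cite{GS09}, the $a$-th power map of $\mathrm B\Gm$ induces a ring map $\psi^a\colon\KGL[1/a]\to\KGL[1/a]$ that multiplies the Bott element by $a$. It is the identity on the zeroth slice, which is the zeroth slice of the sphere \cite{Le08}. So it acts by $a^q$ on the $q$-th slice.

Put $h^j(-)=[-,\Sigma^jM]\otimes\Q$. The filtration gives a spectral sequence with columns $h^*(\Z(q)[2q])$. It has finitely many nonzero terms in each total degree and converges to $h^*(\tau_{\ge1}\omega^\infty\KGL)=0$. The operation $\psi^a$ acts on distinct columns by distinct scalars, so all differentials vanish. Thus $h^*(\Z(q))=0$.

\textit{The Witt sheaf.} In positive characteristic $4\W=0$, so let $k=\Q$. Recall from \cite[\S\S6--7]{An17} that $\KW=\KO[\eta^{-1}]$ represents the $4$-periodic derived Witt groups, and that $\KO^{a,b}\to\KW^{a,b}$ is an isomorphism on smooth varieties for $a>2b$. Put
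\[
E_m=\tau_{\ge1}\omega^\infty\Sigma^{4-m,2-m}\KO,\qquad E=\tau_{\ge1}\omega^\infty\Sigma^{4,2}\KW.
\]
The canonical map $c_m\colon E_m\to E$ is an isomorphism on $\pi_i$ for $i<m$. Since $\eta\rho=-2$ on $\KW$, the composition
\[
E_m\xrightarrow{\rho^m}E_0\xrightarrow{c_0}E
\]
equals $\pm2^mc_m$. Let $x\in[E,\Sigma^jM]$ with $M$ torsion and take $m>j$. The class $c_0^*x$ is torsion because $E_0$ is tame. Hence $c_m^*x$ is torsion, and so is $x$. Thus $E$ is tame.

The homotopy sheaves of $E$ are $\W$ in degrees $2,6,10,\dots$ and zero otherwise. The cofiber of the periodicity map $\Sigma^4E\to E$ is therefore $\Sigma^2\W$, and $\W$ is tame.
\end{proof}

\section{Homotopy sheaves of spheres}

\begin{definition}
For even $q\ge2$ put $\tH^1(q)=\pi_{q-1}G^q$. In all other cases put $\tH^j(q)=\HH^j(q)$. For $q\ge1$ let $B_q$ be the fiber of the composition $G^q\to\mathbf K^{MW}_q\to\W$. Rationally this composition is the projection onto $(G^-)^{\wedge q}$, so $(B_q)_\Q=(G^+)^{\wedge q}$.
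\end{definition}

\begin{lemma}\label{lm:Bq}
Let $k$ be a prime field. Then $B_q$ is tame and $\pi_jB_q\sim\tH^{q-j}(q)$ for all $j$. For even $q$ there is an exact sequence $0\to\W\to\tH^1(q)\to\HH^1(q)\to0$ modulo sheaves of finite exponent.
\end{lemma}
\begin{proof}
Let $F$ be the fiber of $B_q\to G^q\to\Z(q)[q]$. Both $B_q$ and $F$ are tame by Theorem~\ref{thm:tame}. If $k$ is finite or $q$ is odd, then $F_\Q=0$ by Theorem~\ref{thm:square} and Corollary~\ref{cor:exotic}. In these cases Lemma~\ref{lm:isogeny} finishes the proof, since $\W\sim0$ for finite $k$.

Let $k=\Q$ and let $q$ be even. By Corollary~\ref{cor:exotic} and \eqref{eq:lift} there is a rational equivalence $F\to\Sigma^{q-1}\W$. It is an isogeny by Lemma~\ref{lm:isogeny}. In view of the long exact sequence of homotopy sheaves, it remains to show that the composition
\[
\HH^0(q)\to\pi_{q-1}F\to\W
\]
is zero. Let $K$ be a finitely generated field over $\Q$ and put $A=H^0(K,\Z(q))$. By Voevodsky's comparison with \'etale cohomology \cite{Vo03}, the group $A$ has no $2$-torsion and $A/2^m$ embeds in $H^0(K,\mu_{2^m}^{\otimes q})$. The order of the latter group is bounded independently of $m$, because the cyclotomic character of $K$ has open image. As $|A/2^m|=|A/2|^m$, we get $A=2A$. The image of $A$ in $W(K)$ thus lies in all the powers of the fundamental ideal. Their intersection is zero by the Arason--Pfister theorem.
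\end{proof}

We use the following properties of the Goodwillie tower $\{P_rT\}$ of a pointed simply connected topological space $T$ \cite{Go03,Jo95,AM99}. The tower converges to $T$. The fiber of $P_rT\to P_{r-1}T$ is $\Omega^\infty D_r(\Sigma^\infty T)$, where
\[
D_r(E)=(\partial_r\wedge E^{\wedge r})_{h\Sigma_r}
\]
and $\partial_r$ is a wedge of $(r-1)!$ spheres of dimension $1-r$. One has $D_1E=E$ and $D_2E=\Sigma^{-1}(E\wedge E)_{h\Sigma_2}$. If $T$ is a sphere, then $D_r(\Sigma^\infty T)$ is rationally trivial for $r\ge3$.

Apply the tower sectionwise to a presheaf $X$ of pointed simply connected spaces, and then apply $\Lmot$. By Theorem~\ref{thm:morel}(4) we obtain a tower whose layers are the infinite loop spaces of the objects $D_r(\Sigma^\infty X)$ of $\cS$. The $r$-th layer is $(r+1)$-connective, and each $\piA_i(X)$ agrees with the $i$-th homotopy sheaf of a finite stage. If $\Sigma^\infty X$ is tame, then so are all the $D_r(\Sigma^\infty X)$, by Lemma~\ref{lm:tame}. This applies to every simply connected motivic space, through its sectionwise simply connected cover.

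\begin{lemma}\label{lm:whitehead}
Let $f\colon X\to Y$ be a map of pointed motivic spaces such that $\Sigma^\infty f$ is a rational equivalence of tame objects. Suppose that $X$ and $Y$ are both simply connected, or that both are connected loop spaces. Then $f$ is an isogeny.
\end{lemma}
\begin{proof}
In the simply connected case $f$ induces isogenies on all the layers, by Lemma~\ref{lm:isogeny}. The five lemma gives the claim.

In the second case let $J$ be the monad $\Omega\Sigma$ on pointed connected motivic spaces. By the James splitting $\Sigma^\infty JX\simeq\bigoplus_{r\ge1}\Sigma^\infty X^{\wedge r}$, the first case applies to $\Sigma f$ and to $\Sigma Jf$. Hence $Jf$ and $J^2f$ are isogenies. The diagram $X\to JX\rightrightarrows J^2X$ is natural for all pointed maps, and it is a split equalizer in the homotopy category when $X$ is a loop space. So $\pi_if$ is the map induced on equalizers by two isogenies.
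\end{proof}

\begin{theorem}\label{thm:spheres}
Let $k$ be any field, $q\ge1$ and $n=p-q$. Suppose that $n\ge2$, or that $(p,q)$ is $(2,1)$ or $(3,2)$. Then for $i\ge2$
\[
\piA_i(\Sph^{p,q})\sim \tH^{p-i}(q)\oplus\big[\tH^{2p-1-i}(2q)\big]_{2\mid p}\oplus\big[\W\big]_{i=n}\oplus\big[\W\big]_{2\mid n,\ i=2n-1}.
\]
The exact sequence of Lemma~\ref{lm:Bq} holds over $k$. All the exponents are bounded in terms of $p,q,i$ and the characteristic.
\end{theorem}
\begin{proof}
Pullback from the prime field is exact on sheaves, commutes with $\Lmot$ and preserves the sheaves in the statement, since the extension is essentially smooth \cite[Appendix~A]{Ho15}. So we may assume that $k$ is a prime field. This also gives the claim about the bounds.

Let $n\ge2$ and put $E=\Sigma^\infty\Sph^{p,q}=\Sigma^nG^q$. Then $E_\Q=E^+\oplus E^-$, where $E^+=\Sigma^n(G^+)^{\wedge q}$ and $E^-=\Sigma^n\W_\Q$. By Lemma~\ref{lm:minus} we have $E^+\wedge E^-=0$. The switch equals $(-1)^p$ on $E^+\wedge E^+$ and $(-1)^n$ on $E^-\wedge E^-$. Thus $\Sigma_r$ acts on $(E^\pm)^{\wedge r}$ through a character $\chi^\pm$, trivial or sign, and
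\[
(D_rE)_\Q=\bigoplus_\pm\,(\partial_r\otimes\chi^\pm)_{h\Sigma_r}\otimes(E^\pm)^{\wedge r}.
\]
Up to a shift, the first factor is the rational $r$-th layer of an even or an odd topological sphere. It vanishes for $r\ge3$, and for $r=2$ it is nonzero exactly for the trivial character. Lemma~\ref{lm:isogeny} and Theorem~\ref{thm:tame} now give
\begin{equation}\label{eq:layers}
\begin{gathered}
\pi_iD_1E\sim\pi_{i-n}(B_q\oplus\W),\qquad \pi_iD_rE\sim0\quad(r\ge3),\\
\pi_iD_2E\sim\pi_{i-2n+1}\big([B_{2q}]_{2\mid p}\oplus[\W]_{2\mid n}\big).
\end{gathered}
\end{equation}
In particular, the map from $\Lmot\Sph^{p,q}$ to the second stage of the tower is an isogeny.

It remains to split the second stage. For a pointed topological space $Z$ put $T=\Sigma^2Z$. The James--Hopf map followed by the projection to homotopy orbits is a natural map
\[
\theta\colon\Omega T\to\Omega^\infty\Sigma^\infty(\Sigma Z\wedge\Sigma Z)\to\Omega\,\Omega^\infty D_2(\Sigma^\infty T).
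\]
Its target is a $2$-homogeneous functor of $Z$, so $\theta$ factors through $\Omega P_2T$. Restricting to the second layer we get an endomorphism of this homogeneous functor. By Goodwillie's classification \cite{Go03} it is induced by an equivariant endomorphism of the coefficient spectrum, which is a sphere. The degree of this endomorphism is nonzero, since for $Z=\Sph^0$ the map $\theta$ detects $\pi_3(\Sph^2)\otimes\Q$.

Apply this sectionwise to $Z=\Sph^{p-2,q}$ and localize. We obtain maps
\[
\pi_iD_2E\to\pi_i\Lmot P_2\Sph^{p,q}\to\pi_iD_2E
\]
whose composition is induced by a rational self-equivalence of $D_2E$. By Lemma~\ref{lm:isogeny} this composition is an isogeny, for every $i$. Hence $\piA_i(\Sph^{p,q})\sim\pi_iD_1E\oplus\pi_iD_2E$. The formula follows from \eqref{eq:layers} and Lemma~\ref{lm:Bq}.

Now let $(p,q)=(3,2)$ and $E=\Sigma G^2$. The space $\Lmot\Sph^{3,2}\simeq\Lmot\mathrm{SL}_2$ is a connected loop space. By the Snaith splitting, $\Sigma^\infty\Omega^\infty E\simeq\bigoplus_{r\ge1}(E^{\wedge r})_{h\Sigma_r}$, which is tame. The summands with $r\ge2$ are rationally trivial, because $p$ and $n$ are both odd. By Lemma~\ref{lm:whitehead} the map $\Lmot\Sph^{3,2}\to\Omega^\infty E$ is an isogeny, and this gives the formula. Finally, $\piA_i(\PP^1)=\piA_i(\A^2-\{0\})$ and $\HH^{2-i}(1)=0$ for $i\ge2$, which settles the case $(2,1)$.
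\end{proof}

\begin{remark}
For punctured affine spaces the theorem reads as follows. Modulo sheaves of finite exponent, the sheaf $\piA_i(\A^q-\{0\})$, $q\ge3$, differs from $\HH^{2q-1-i}(q)$ in only two degrees, each time by a copy of $\W$. These degrees are $q-1$ and $2q-3$ for odd $q$, and $q-1$ and $2q-2$ for even $q$.
\end{remark}

\section{Lie models}

The field $k$ is again perfect. Quillen's theorem \cite{Qu69} gives an equivalence $\lambda$ from pointed simply connected rational spaces to $1$-connective Lie algebras in $D(\Q)$. There are natural identifications of $\pi_iT$ with $H_{i-1}(\lambda T)$, and of the reduced rational chains of $T$ with the reduced Chevalley--Eilenberg complex $\CE(\lambda T)$. A simply connected motivic space is \textit{rational} if its homotopy sheaves are sheaves of $\Q$-vector spaces.

\begin{lemma}\label{lm:quillen}
There is an equivalence $X\mapsto\fg_X$ from pointed simply connected rational motivic spaces to $1$-connective Lie algebras in $\cD$. It satisfies $\pi_iX=\pi_{i-1}\fg_X$ and $\CE(\fg_X)=\Sigma^\infty X\otimes\Q$. The object $\fg_X$ is $1$-effective if and only if $\CE(\fg_X)$ is.
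\end{lemma}
\begin{proof}
Apply $\lambda$ sectionwise to presheaves. On either side, the category of sheaves with the given connectivity is the localization of presheaves at the maps inducing isomorphisms on homotopy sheaves. The right adjoint is the sectionwise connective cover. So $\lambda$ descends to sheaves. On either side $\A^1$-invariance means that the homotopy sheaves lie in $\HI$, which gives the equivalence. The formula for $\CE$ holds because $\Lmot$ is symmetric monoidal and preserves colimits.

Put $\fg=\fg_X$. The object $\CE(\fg)$ has an increasing filtration with graded pieces $\operatorname{Sym}^r(\Sigma\fg)$, $r\ge1$. So it is $1$-effective if $\fg$ is.

Suppose that $\fg$ is not $1$-effective. By Postnikov towers there is a rational $M\in\HI$ with $M_{-1}=0$ and $[\fg,\Sigma^jM]\ne0$. Choose such a pair with $j\ge1$ minimal. Let $\mathcal B$ be the class of $B\in\cD$ with $\Omega_GB=0$ and $\pi_iB=0$ for $i>0$. It is stable under $\iHom(U_+,-)$. By minimality it is then stable under $\Sigma^j\iHom(\fg,-)$. Therefore
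\[
[\operatorname{Sym}^r(\Sigma\fg),\Sigma^iM]=0\qquad\text{for } i<r(j+1).
\]
Since $j+2<2(j+1)$, every map $\Sigma\fg\to\Sigma^{j+1}M$ extends to $\CE(\fg)$. Hence $\CE(\fg)$ is not $1$-effective.
\end{proof}

For any pointed simply connected motivic space $X$, sectionwise rationalization of its simply connected cover gives a rational motivic space with homotopy sheaves $\pi_iX\otimes\Q$. We write $\fg_X$ for its Lie algebra and put $\fm_X=\gamma^*\fg_X$. The next theorem applies to $\A^1$-simply connected smooth varieties by Lemma~\ref{lm:connected}.

\begin{theorem}\label{thm:lie}
Let $X$ be a pointed simply connected motivic space such that $\Sigma^\infty X\otimes\Q$ is $1$-effective. Then $\CE(\fm_X)$ is the reduced motive of $X$, and there is a cartesian square of Lie algebras
\[
\xymatrix{\fg_X\ar[r]\ar[d]&\gamma_*\fm_X\ar[d]\\ \W_\Q\wedge\fg_X\ar[r]&\W_\Q\wedge\gamma_*\fm_X.}
\]
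\begin{enumerate}
\item If $k$ is not formally real, then $\piA_i(X)\otimes\Q\cong H_{i-1}(\fm_X)$. Moreover, $X\mapsto\fm_X$ is an equivalence from the rational spaces as above to the $1$-connective Lie algebras in $\DM$ whose underlying motive has the form $N(1)$ with $N$ effective.
\item If $k=\R$, then the lower arrow is the tensor product of $\W_\Q$ with the Quillen model of the map $X(\R)_\Q\to(X(\CC)_\Q)^{hC_2}$.
\end{enumerate}
\end{theorem}
\begin{proof}
The functor $\gamma^*$ is symmetric monoidal and preserves colimits, so it commutes with $\CE$. The square consists of Lie algebras because $L$ and $\W_\Q\wedge-$ are monoidal localizations. By Lemma~\ref{lm:quillen} the object $\fg_X$ is $1$-effective, so the square is cartesian by Theorem~\ref{thm:square}. Claim (1) follows from that lemma and the last part of that theorem.

For (2), recall that the real realization of a presheaf $Y$ is the colimit of the $Y(U)$ over the $\infty$-category of pairs $(U,x)$, where $x$ is a point of the homotopy type $U(\R)$. The functor $U\mapsto U(\R)$ preserves finite products, so this colimit is sifted. It therefore commutes with rationalization, with $\lambda$, and with forgetting the Lie structure. Thus $\fg_X(\R)\simeq\lambda(X(\R)_\Q)$. The same holds for complex points, compatibly with conjugation and with the inclusion of real points. On both sides of Quillen's equivalence, homotopy fixed points of $C_2$ have the invariants as their homotopy groups, so $\lambda$ commutes with them. Theorem~\ref{thm:real} now gives (2).
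\end{proof}

The exact sequence of Theorem~\ref{thm:intro_lie} is the sequence of homotopy sheaves for the upper arrow of this square, with $\mathbf V_i$ the sheaf $\pi_{i-1}$ of the common fiber of the two horizontal arrows.

\begin{thebibliography}{XXXXXX}

\bibitem[An17]{An17} A.~Ananyevskiy, \emph{Stable operations and cooperations in derived Witt theory with rational coefficients,} Ann. K-Theory 2 (2017).

\bibitem[ALP17]{ALP17} A.~Ananyevskiy, M.~Levine, I.~Panin, \emph{Witt sheaves and the $\eta$-inverted sphere spectrum,} J. Topol. 10 (2017).

\bibitem[AM99]{AM99} G.~Arone, M.~Mahowald, \emph{The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres,} Invent. Math. 135 (1999).

\bibitem[ABEH25]{ABEH25} A.~Asok, T.~Bachmann, E.~Elmanto, M.~J.~Hopkins, \emph{Unstable motivic and real-\'etale homotopy theory,} arXiv:2501.15651.

\bibitem[ABH23]{ABH23} A.~Asok, T.~Bachmann, M.~J.~Hopkins, \emph{On $\PP^1$-stabilization in unstable motivic homotopy theory,} arXiv:2306.04631.

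\bibitem[AF14]{AF14} A.~Asok, J.~Fasel, \emph{A cohomological classification of vector bundles on smooth affine threefolds,} Duke Math. J. 163 (2014).

\bibitem[AFH22]{AFH22} A.~Asok, J.~Fasel, M.~J.~Hopkins, \emph{Localization and nilpotent spaces in $\A^1$-homotopy theory,} Compos. Math. 158 (2022).

\bibitem[AWW17]{AWW17} A.~Asok, K.~Wickelgren, B.~Williams, \emph{The simplicial suspension sequence in $\A^1$-homotopy,} Geom. Topol. 21 (2017).

\bibitem[Ay14]{Ay14} J.~Ayoub, \emph{L'alg\`ebre de Hopf et les groupes de Galois motiviques d'un corps de caract\'eristique nulle, I,} J. Reine Angew. Math. 693 (2014).

\bibitem[Bac18]{Bac18} T.~Bachmann, \emph{Motivic and real \'etale stable homotopy theory,} Compos. Math. 154 (2018).

\bibitem[Bac20]{Bac20} T.~Bachmann, \emph{The zeroth $\PP^1$-stable homotopy sheaf of a motivic space,} arXiv:2003.12021.

\bibitem[BE21]{BE21} T.~Bachmann, E.~Elmanto, \emph{Voevodsky's slice conjectures via Hilbert schemes,} Algebr. Geom. 8 (2021).

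\bibitem[BH20]{BH20} T.~Bachmann, M.~J.~Hopkins, \emph{$\eta$-periodic motivic stable homotopy theory over fields,} arXiv:2005.06778.

\bibitem[BY20]{BY20} T.~Bachmann, M.~Yakerson, \emph{Towards conservativity of $\Gm$-stabilization,} Geom. Topol. 24 (2020).

\bibitem[CD19]{CD19} D.-C.~Cisinski, F.~D\'eglise, \emph{Triangulated categories of mixed motives,} Springer, 2019.

\bibitem[Fe20]{Fe20} N.~Feld, \emph{MW-homotopy sheaves and Morel generalized transfers,} arXiv:2007.15069.

\bibitem[GS09]{GS09} D.~Gepner, V.~Snaith, \emph{On the motivic spectra representing algebraic cobordism and algebraic K-theory,} Doc. Math. 14 (2009).

\bibitem[Go03]{Go03} T.~Goodwillie, \emph{Calculus III: Taylor series,} Geom. Topol. 7 (2003).

\bibitem[Gu19]{Gu19} G.~Guzman, \emph{Rational and $p$-local motivic homotopy theory,} arXiv:1911.05061.

\bibitem[Ho15]{Ho15} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology,} J. Reine Angew. Math. 702 (2015).

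\bibitem[Iw20]{Iw20} I.~Iwanari, \emph{Motivic rational homotopy type,} High. Struct. 4 (2020).

\bibitem[Jo95]{Jo95} B.~Johnson, \emph{The derivatives of homotopy theory,} Trans. Amer. Math. Soc. 347 (1995).

\bibitem[Le08]{Le08} M.~Levine, \emph{The homotopy coniveau tower,} J. Topol. 1 (2008).

\bibitem[MVW06]{MVW06} C.~Mazza, V.~Voevodsky, C.~Weibel, \emph{Lecture notes on motivic cohomology,} Amer. Math. Soc., 2006.

\bibitem[Mo05]{Mo05} F.~Morel, \emph{The stable $\A^1$-connectivity theorems,} K-Theory 35 (2005).

\bibitem[Mo12]{Mo12} F.~Morel, \emph{$\A^1$-algebraic topology over a field,} Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[MV99]{MV99} F.~Morel, V.~Voevodsky, \emph{$\A^1$-homotopy theory of schemes,} Publ. Math. IH\'ES 90 (1999).

\bibitem[Qu69]{Qu69} D.~Quillen, \emph{Rational homotopy theory,} Ann. of Math. 90 (1969).

\bibitem[ST15]{ST15} M.~Schlichting, G.~Tripathi, \emph{Geometric models for higher Grothendieck--Witt groups in $\A^1$-homotopy theory,} Math. Ann. 362 (2015).

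\bibitem[Ve17]{Ve17} A.~Vezzani, \emph{Effective motives with and without transfers in characteristic $p$,} Adv. Math. 306 (2017).

\bibitem[Vo03]{Vo03} V.~Voevodsky, \emph{Motivic cohomology with $\Z/2$-coefficients,} Publ. Math. IH\'ES 98 (2003).

\bibitem[Vo10]{Vo10} V.~Voevodsky, \emph{Cancellation theorem,} Doc. Math., Extra Vol. Suslin (2010).

\end{thebibliography}
\end{document}
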